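\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cEnd}{{\mathcal E}nd}
\DeclareMathOperator{\cHom}{{\mathcal H}om}

\newtheorem{theorem}{Theorem}[section]
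\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Murphy's law for moduli of sheaves on a fixed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective surface with a finite \'etale cover that dominates a product of two curves of genus at least two.

We prove that every singularity defined over $\QQ$ occurs, with its scheme structure and up to smooth factors, in the moduli of simple vector bundles on $X$ with vanishing Chern classes. For every polarization, it also occurs in the moduli of stable sheaves on $X$ with $c_1=0$ and $c_2=1$. This value of $c_2$ is the least possible.

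When $X$ is itself such a product, every singularity occurs in the moduli of slope stable vector bundles. This answers, over $\CC$, a question of Vakil.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper $X$ is a smooth connected projective surface over $\CC$, and Chern classes are taken in rational cohomology. We write $\Spl(r;c_1,c_2)$ for the moduli space of simple sheaves of rank $r$ on $X$, and $M_H(r;c_1,c_2)$ for its open subspace of sheaves which are Gieseker stable for a polarization $H$.

Two germs have the same \emph{singularity type} if their completed local rings become isomorphic after adjoining power series variables. Following Vakil \cite{Va}, a collection of moduli spaces over $\CC$ satisfies \emph{Murphy's law} if it exhibits the type of $(Z_\CC,z)$ for every scheme $Z$ of finite type over $\QQ$ and every $z\in Z(\CC)$.

Most general results on moduli of sheaves on a given surface say that they behave well. They are smooth on K3 and abelian surfaces \cite{Mu}. On any surface, $M_H(r;c_1,c_2)$ is generically smooth of the expected dimension once $c_2$ is large \cite{GiL,OG}. For small $c_2$ there are non-reduced and disconnected examples; see for instance \cite{MS} and \cite{CHK}. Vakil proved Murphy's law for stable sheaves by using ideal sheaves on $\PP^5$, and asked whether it holds for vector bundles on smooth surfaces \cite[Section 2]{Va}. Related universality theorems are known for toric vector bundles \cite{Pa} and for representations of Artin groups \cite{KM}. In both, the variety or the group is built from the singularity.

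Our starting point is the work of Fantechi and Mir\'o-Roig \cite{FM}, who construct smooth open subspaces of moduli of simple bundles from generalized syzygy bundles. Their open embedding theorem rarely applies to surfaces, and it requires $H^1(\cO_X)=0$ because otherwise the trivial bundle deforms. We study a situation where both difficulties are present, and show that deformations of flat bundles then produce every singularity. Our assumption is the following.

\medskip
\noindent$(\ast)$\quad\emph{Some finite \'etale cover of $X$ admits a surjective morphism onto a product of two curves of genus at least two.}
\medskip

It depends only on the fundamental group of $X$. It holds for all ramified covers of such products, for some rigid surfaces with $p_g=q=0$, and for some ball quotients (see Section \ref{sec_ex}). Our main results are the following.

\begin{theorem}\label{thm_simple}
Assume that $X$ satisfies $(\ast)$. Then the loci of vector bundles in the spaces $\Spl(r;0,0)$, $r\ge1$, satisfy Murphy's law.
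\end{theorem}

\begin{theorem}\label{thm_stable}
Assume that $X$ satisfies $(\ast)$, and let $H$ be any polarization. Then the spaces $M_H(r;0,1)$, $r\ge 1$, satisfy Murphy's law.
\end{theorem}

Thus the surface, the polarization and both Chern classes are fixed, and only the rank depends on the singularity. The statement is false for $c_2\le0$ (Remark \ref{sharp}). The sheaves in Theorem \ref{thm_stable} are locally free away from one point. On products we also obtain slope stable bundles.

\begin{theorem}\label{thm_bundles}
Let $X=C_1\times C_2$, where the curves have genera $g_1,g_2\ge2$, and let $H$ have bidegree $(m,1)$ with $m>g_1$. Then the moduli spaces of $\mu_H$-stable vector bundles on $X$ satisfy Murphy's law.
\end{theorem}

The idea of the proof is clearest on a product. Let $A$ be a finite dimensional algebra. We twist the trivial bundle with fibre $A$ by left multiplications along $C_1$ and by right multiplications along $C_2$. A deformation of the resulting bundle $E$ gives two sets of operators on $A$, and the integrability condition says that the two sets commute. Left and right multiplications are each other's commutants, and this forces the deformation to come from a deformation of the algebra. So $E$ and $A$ have deformation spaces of the same singularity type. We choose $A$ by means of Mn\"ev's theorem.

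For general $X$, generic vanishing controls the additional first order deformations, and this gives Theorem \ref{thm_simple}. For Theorem \ref{thm_stable} we take the kernel of a surjection from $E$ to a skyscraper sheaf. The main point is that this kernel does not deform to a locally free sheaf, even infinitesimally. For Theorem \ref{thm_bundles} we extend $E$ by a line bundle of degree $-1$.

Let us comment on the assumptions. The genus condition guarantees that any two line bundles of degree zero on $C_i$ have a nontrivial extension, and two curves are needed to obtain the commutation relations. Some assumption is necessary, by \cite{Mu}. We do not settle the case of an arbitrary surface of general type; in particular, the method says nothing about simply connected surfaces.

\section{Notation and background material}

Deformation functors are defined on local Artinian $\CC$-algebras $R$, and $\Def_E$ denotes the deformation functor of a sheaf $E$. If $E$ is simple, it is prorepresented by the completed local ring of the moduli space. We use the infinitesimal criterion for smoothness in the following form (compare \cite[Section 2.3]{FM}). A morphism of deformation functors is smooth if it is surjective on tangent spaces and if, for each small extension $R'\to R$, an object over $R$ lifts whenever its image does.

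\subsection{Incidence schemes}

Given finite sets of indices $i$ and $j$ and a set $\Sigma$ of pairs $(i,j)$, let $Z_\Sigma$ be the affine scheme of vectors $p_i\in\CC^3$ and covectors $l_j\in(\CC^3)^*$ such that $l_j(p_i)=0$ for $(i,j)\in\Sigma$.

\begin{theorem}[Mn\"ev--Sturmfels; {\cite[Theorem 1.3]{LV}}]\label{mnev}
Let $Z$ be of finite type over $\QQ$ and $z\in Z(\CC)$. Then $(Z_\CC,z)$ has the singularity type of some $Z_\Sigma$ at a point where the $p_i$ are nonzero and span $\CC^3$, the $l_j$ are nonzero and span $(\CC^3)^*$, and $l_j(p_i)\neq0$ for $(i,j)\notin\Sigma$.
\end{theorem}

In \cite{LV} this is stated for points and lines in $\PP^2$, with four of the points fixed. Letting these move, choosing representatives in $\CC^3$ and its dual, and adding three general lines only introduces smooth factors.

\subsection{Extensions of flat bundles}

A \emph{flat} bundle will always be a unitary flat bundle; every element of $\Pic^0$ is one. Irreducible flat bundles are slope stable for every polarization. For $F$ flat, let $\cH^k(F)\cong H^k(F)$ be the space of harmonic $(0,k)$-forms with values in $F$. These are the conjugates of the holomorphic $k$-forms with values in $F^*$, so products of harmonic $(0,*)$-forms are harmonic.

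The next lemma is a variant of the argument by which Nadel \cite{Na} and Goldman--Millson \cite{GM} showed that flat bundles have quadratic deformation spaces.

\begin{lemma}\label{model}
Let $E_0=\bigoplus_k E_0^k$ be a finite sum of flat bundles and let
\[
\cC:=\{\xi\in\cH^1(\cEnd E_0)\mid \xi\wedge\xi=0\},
\]
with its natural scheme structure. Let $\theta\in\cC$ map each $E_0^k$ to $E_0^{k+1}$, and let $E$ be the holomorphic bundle $(E_0,\bar\partial+\theta)$.
\begin{enumerate}
\item $\End(E)=\{z\in\End(E_0)\mid[\theta,z]=0\}$. For $F$ flat, $\Hom(F,E)=\{z\in\Hom(F,E_0)\mid\theta z=0\}$.
\item The formal neighbourhood of $\theta$ in $\cC$ maps smoothly to $\Def_E$. The obstruction to lifting the image of $\xi\in\cC(R)$ along a small extension is represented by $\xi'\wedge\xi'$, for any harmonic lift $\xi'$ of $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $(\cH^*(\cEnd E_0),[\theta,\cdot])$ is a differential graded subalgebra of the Dolbeault algebra of $\cEnd E$. The grading of $E_0$ induces a finite filtration on both, and the inclusion is a quasi-isomorphism on graded pieces by Hodge theory. Hence it is a quasi-isomorphism. The same holds for $\cHom(F,E)$, which gives (1).

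By the equivalence theorem \cite[Theorem 2.4]{GM}, $\Def_E$ is the quotient of the Maurer--Cartan functor of this subalgebra by a smooth group. The Maurer--Cartan equation for $\xi-\theta$ is $\xi\wedge\xi=0$. This gives (2).
\end{proof}

\subsection{Fibrations and generic vanishing}

Let $Y$ be a smooth projective surface and $\Omega:=H^0(\Omega^1_Y)$. A \emph{fibration} is a surjection $\phi:Y\to C_\phi$ onto a smooth curve with connected fibres. Fibrations with the same fibres are identified. A \emph{pencil} is a fibration whose base has genus at least two. We omit $\phi^*$ when pulling back bundles and forms, and we put $\Omega_\phi:=H^0(K_{C_\phi})\subset\Omega$.

Recall that $\Omega_\phi$ is the kernel of restriction to any smooth fibre. Similarly, if $P$ is flat on $C_\phi$, a holomorphic $P$-valued $1$-form on $Y$ which vanishes on all smooth fibres comes from $C_\phi$. If $\psi\ne\phi$, a general fibre of $\phi$ dominates $C_\psi$, so forms coming from $C_\psi$ restrict injectively to it.

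\begin{lemma}\label{wedge}
Let $U$ be a space of holomorphic $P$-valued $1$-forms on $C_\phi$. Let $V$ be a space of holomorphic $Q$-valued $1$-forms on $Y$ which restricts injectively to a general fibre of $\phi$. Then the wedge product $U\otimes V\to H^0(K_Y\otimes P\otimes Q)$ is injective.
\end{lemma}

\begin{proof}
Suppose $\sum\eta_k\wedge\sigma_k=0$, with the $\sigma_k\in V$ independent. Along the fibre over a general point $c$ this gives $\sum\eta_k(c)\otimes\sigma_k|_{\phi^{-1}(c)}=0$. Hence $\eta_k(c)=0$ for all $k$ and general $c$.
\end{proof}

For a subtorus $T\subset\Pic^0(Y)$, let $\Omega_T\subset\Omega$ be the conjugate of its tangent space. The following is the method of Green and Lazarsfeld \cite{GL}.

\begin{lemma}\label{gv}
Let $T\neq0$ and let $P\in T$ be general. Then $H^0(P)=0$. Moreover:
\begin{enumerate}
\item if $\Omega_T\wedge\Omega_T\ne0$, then $H^1(Y,P)=0$;
\item otherwise $T\subset\Pic^0(C_\phi)$ for a fibration $\phi$, and $\cH^1(Y,P)=\cH^1(C_\phi,P)$.
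\end{enumerate}
Case (1) holds if $T$ contains nonzero subtori coming from two distinct fibrations.
\end{lemma}

\begin{proof}
Near a general point of $T$, cohomology commutes with base change. So every class in $H^1(P)$ extends to first order along $T$, that is, its cup product with any tangent vector to $T$ is zero. Conjugating, we get $\sigma\wedge\Omega_T=0$ for all $\sigma\in H^0(\Omega^1_Y\otimes P^{-1})$. In case (1) this forces $\sigma=0$. Otherwise the map from $Y$ to the dual torus of $T$ has a curve as its image. Its Stein factorization is the required $\phi$, and $\sigma$ vanishes on the smooth fibres of $\phi$.
\end{proof}

\section{Definition of the bundle $E$}

From now on we fix a singularity type and a point $(p,l)\in Z_\Sigma$ realizing it as in Theorem \ref{mnev}. We attach to this point an algebra, and then a bundle on $X$.

\subsection{The algebra of a configuration}

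Let $I$ be the disjoint union of the indices $i$, the indices $j$, and two symbols $s,t$. We define $A=\bigoplus_{a,b\in I}A_{ab}$ as follows. We put $A_{aa}=\CC e_a$ and $A_{st}=\CC^3$. We put $A_{ab}=\CC x_{ab}$ when $(a,b)$ is one of
\[
(s,i),\quad(i,t),\quad(t,j),\quad(s,j),\quad\text{or}\quad(i,j)\notin\Sigma .
\]
All other summands are zero. Let $\eps_a$ be the projector onto $\bigoplus_bA_{ab}$, and $\eps'_b$ the projector onto $\bigoplus_aA_{ab}$.

We require $e_a$ to act as $\eps_a$ on the left and as $\eps'_a$ on the right. The only other products which can be nonzero are
\begin{equation}\label{products}
\begin{aligned}
x_{si}x_{it}&=p_i, &\qquad z\,x_{tj}&=l_j(z)\,x_{sj}\quad(z\in A_{st}),\\
x_{it}x_{tj}&=c_{ij}x_{ij}, & x_{si}x_{ij}&=d_{ij}x_{sj}\quad((i,j)\notin\Sigma).
\end{aligned}
\end{equation}
Associativity has to be checked only on $x_{si}x_{it}x_{tj}$, where it reads
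\begin{equation}\label{assoc}
l_j(p_i)=0\ \text{ for }(i,j)\in\Sigma,\qquad l_j(p_i)=c_{ij}d_{ij}\ \text{ for }(i,j)\notin\Sigma.
\end{equation}
We take $c_{ij}=1$ and $d_{ij}=l_j(p_i)$. Then $A$ is an associative algebra with unit $1=\sum e_a$.

We call $x_{si}$, $x_{it}$, $x_{tj}$ the \emph{arrows}. Together with the $e_a$ they generate $A$, and $A$ is graded by giving them degree one. Left and right multiplication by $z$ are denoted by $\lambda_z$ and $\rho_z$.

\begin{definition}
Let $\Alg(R)$ be the set of associative $R$-bilinear products on $A_R:=A\otimes R$ which lift the product of $A$ and satisfy $\lambda_{e_a}=\eps_a$ and $\rho_{e_a}=\eps'_a$ for all $a$.
\end{definition}

\begin{lemma}\label{alg}
\begin{enumerate}
\item The functor $\Alg$ is the product of a smooth functor and the formal neighbourhood of $(p,l)$ in $Z_\Sigma$.
\item For every product in $\Alg(R)$, the centre of $A_R$ is $R$.
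\item A nonzero element of $A_{ab}$ is killed on both sides by all arrows if and only if $(a,b)=(s,j)$ for some $j$. Every nonzero two-sided ideal of $A$ contains some $x_{sj}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A product in $\Alg(R)$ has the form \eqref{products}, subject to \eqref{assoc}. The $c_{ij}$ are units, so the second set of equations just determines the $d_{ij}$.

(2) A central element commutes with the $e_a$, so it is $\sum r_ae_a$. Commuting with an arrow $x_{ab}$ gives $r_a=r_b$, and the arrows connect $I$.

(3) The first claim follows from \eqref{products} and the properties of $(p,l)$ in Theorem \ref{mnev}. A nonzero ideal meets some $A_{ab}$ nontrivially, and we apply the first claim to such a summand of maximal degree.
\end{proof}

The next lemma is the double commutant property in families.

\begin{lemma}\label{commutant}
Let $\mathfrak U,\mathfrak V\subset\End_R(A_R)$ be $R$-subalgebras which commute with each other, with all $\eps_a\in\mathfrak U$ and all $\eps'_b\in\mathfrak V$. Suppose that their images in $\End_\CC(A)$ are $\lambda_A$ and $\rho_A$. Then there is a unique product in $\Alg(R)$ for which $\mathfrak U$ and $\mathfrak V$ are the algebras of left and of right multiplications. In particular, each is the commutant of the other.
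\end{lemma}

\begin{proof}
By Nakayama's lemma, $\mathfrak U\cdot1=A_R=\mathfrak V\cdot1$. If $u\in\mathfrak U$ kills $1$, it kills $\mathfrak V\cdot 1$, so $u=0$. Thus evaluation at $1$ is a bijection $\mathfrak U\to A_R$, and we transport the product along it. Then $\mathfrak U$ is the algebra of left multiplications. Its commutant is the algebra of right multiplications, which contains $\mathfrak V$ and equals it because $\mathfrak V\cdot1=A_R$. Finally $\eps_a(1)=e_a=\eps'_a(1)$, so the product lies in $\Alg(R)$.
\end{proof}

\subsection{The covering group}

Taking a Galois closure and Stein factorizations in $(\ast)$, we obtain a Galois \'etale cover $\pi:Y\to X$ with group $G$, and two distinct pencils $\phi_1,\phi_2$ on $Y$ with bases $C_1,C_2$. If $X$ itself dominates a product, we take $G=1$; on a first reading one may keep this case in mind.

An automorphism which fixes $\Omega_\phi$ pointwise, for a pencil $\phi$, preserves $\phi$ and induces the identity on $C_\phi$. After dividing $Y$ by the kernel of the action on $\Omega$, we may therefore assume that $G$ acts faithfully on $\Omega$. For a pencil $\phi$ we define the subgroup
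\[
G_\phi:=\{g\in G\mid (g^*-1)\Omega\subset\Omega_\phi\}.
\]
Let $\Phi$ consist of $\phi_1$, $\phi_2$ and all pencils with $G_\phi\neq1$. Put $\Phi':=\Phi\setminus\{\phi_1,\phi_2\}$ and $G_k:=G_{\phi_k}$.

\begin{lemma}\label{group}
\begin{enumerate}
\item $G_\phi$ preserves $\phi$, acts faithfully on $\Omega_\phi$, and acts trivially on the base of every other pencil.
\item $\Phi$ is finite, and the $G_\phi$ generate their direct product $G_*\subset G$. We have $\Omega=\Omega^{G_*}\oplus\bigoplus_{\phi\in\Phi}\Omega'_\phi$, where $\Omega'_\phi\subset\Omega_\phi$ is the sum of the nontrivial isotypic components for $G_\phi$.
\item If $g\notin G_*$, a general $P\in(g^*-1)\Pic^0(Y)$ has $H^0(P)=H^1(P)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An element $g\in G_\phi$ preserves $\Omega_\phi$, hence $\phi$. It acts trivially on $\Omega/\Omega_\phi$ and has finite order, which gives faithfulness. Let $\psi\ne\phi$ be a pencil and let $\omega,\omega'\in\Omega_\psi$ be independent. Write $g^*\omega=\omega+\tau$ and $g^*\omega'=\omega'+\tau'$ with $\tau,\tau'\in\Omega_\phi$. Then
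\[
0=g^*(\omega\wedge\omega')=\omega\wedge\tau'-\omega'\wedge\tau,
\]
so $\tau=\tau'=0$ by Lemma \ref{wedge}. Thus $g$ fixes $\Omega_\psi$ pointwise.

(2) By (1), distinct $G_\phi$ meet trivially, so $\Phi$ is finite. For $g\in G_\phi$ and $h\in G_\psi$ with $\phi\ne\psi$, both products of $g^*-1$ and $h^*-1$ vanish, so $g$ and $h$ commute. The product is direct because its action on $\Omega_\phi$ recovers the factor in $G_\phi$. The decomposition of $\Omega$ follows.

(3) Apply Lemma \ref{gv} to $T=(g^*-1)\Pic^0(Y)\neq0$, for which $\Omega_T=(g^*-1)\Omega$. In case (1) we are done. In case (2) the curve $C_\phi$ has genus one, since otherwise $g\in G_\phi$. Then $H^1(C_\phi,P)=0$.
\end{proof}

\subsection{The bundle and its simplicity}

Choose general line bundles
\[
L_a\in\Pic^0(C_1),\quad M_b\in\Pic^0(C_2),\quad N_\phi\in\Pic^0(C_\phi),\quad N_0\in\Pic^0(Y/G_*)
\]
for $a,b\in I$ and $\phi\in\Phi'$. On $Y$ put
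\[
N:=N_0\otimes\bigotimes_{\phi\in\Phi'}N_\phi,\qquad \chi_{ab}:=L_a\otimes M_b\otimes N .
\]
We will apply Lemma \ref{gv} to finitely many line bundles, each of which is the image of our choice under a homomorphism of abelian varieties. So we may assume that each is general in the image of its homomorphism.

In particular, $\chi_{ab}\otimes g^*\chi_{a'b'}^{-1}$ is trivial only if $g=1$ and $(a,b)=(a',b')$. Hence the flat bundles $\pi_*\chi_{ab}$ are irreducible and pairwise non-isomorphic. We also have
\begin{equation}\label{cross}
H^k(Y,\chi_{ab}\otimes g^*\chi_{a'b'}^{-1})=0\qquad\text{for }g\notin G_*,\ k=0,1 .
\end{equation}
Indeed, by semicontinuity it suffices to find one choice for which this holds. Take $L_a=L_{a'}$ and $M_b=M_{b'}$. Then $\chi_{ab}=\chi_{a'b'}$ still ranges over all of $\Pic^0(Y)$ by Lemma \ref{group}(2), and Lemma \ref{group}(3) applies.

Both curves have genus at least two. So for each arrow $x=x_{ab}$ we can choose nonzero forms
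\[
\alpha_x\in\cH^1(C_1,L_a\otimes L_b^{-1}),\qquad \beta_x\in\cH^1(C_2,M_a^{-1}\otimes M_b).
\]
The form
\[
\theta:=\sum_x(\alpha_x\otimes\lambda_x+\beta_x\otimes\rho_x)
\]
takes values in the endomorphisms of $\bigoplus\chi_{ab}\otimes A_{ab}$, and raises the degree in $A$ by one. It satisfies $\theta\wedge\theta=0$, because two $(0,1)$-forms from the same curve have zero product and the $\lambda_x$ commute with the $\rho_{x'}$.

\begin{definition}
We put $E_Y:=\big(\bigoplus\chi_{ab}\otimes A_{ab},\ \bar\partial+\theta\big)$ and $E:=\pi_*E_Y$. Thus $E=(E_0,\bar\partial+\theta)$, where $E_0:=\bigoplus\pi_*\chi_{ab}\otimes A_{ab}$.
\end{definition}

The bundle $E$ is an iterated extension of the $\pi_*\chi_{ab}$, so its Chern classes vanish.

\begin{proposition}\label{simple}
The bundle $E$ is simple. Every nonzero homomorphism $\pi_*\chi_{ab}\to E$ is an isomorphism onto one of the subbundles $S_j:=\pi_*\chi_{sj}\otimes x_{sj}$.
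\end{proposition}

\begin{proof}
We use Lemma \ref{model}(1). Two distinct terms of $\theta$ never join the same ordered pair of summands of $E_0$. So an endomorphism of $E$ is an element of $\bigoplus\End(A_{ab})$ commuting with all $\lambda_x$ and $\rho_x$. This is a bimodule endomorphism of $A$, hence a scalar by Lemma \ref{alg}(2). Likewise $\Hom(\pi_*\chi_{ab},E)$ consists of the elements of $A_{ab}$ killed on both sides by all arrows, and we apply Lemma \ref{alg}(3).
\end{proof}

\section{Proof of Theorem \ref{thm_simple}}

We compute the cone $\cC$ of Lemma \ref{model} near $\theta$. There is a decomposition
\[
\cH^k(X,\cHom(\pi_*\chi_{a'b'},\pi_*\chi_{ab}))=\bigoplus_{g\in G}\cH^k(Y,\chi_{ab}\otimes g^*\chi_{a'b'}^{-1}).
\]
The summands with $g\in G_*$ form a subalgebra of $\cH^*(\cEnd E_0)$, namely the corresponding algebra for the cover $Y\to Y/G_*$. By \eqref{cross} it contains all of $\cH^1(\cEnd E_0)$. So $\cC$ does not change if we replace $X$ by $Y/G_*$, and in this section we assume $G=G_*$.

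\subsection{Harmonic one-forms}

Put
\[
\bL_a:=\bigoplus_{g\in G_1}g^*L_a,\qquad \bM_b:=\bigoplus_{g\in G_2}g^*M_b,\qquad \bN_\phi:=\bigoplus_{g\in G_\phi}g^*N_\phi .
\]
By Lemma \ref{group}, we have an isomorphism of $G$-equivariant bundles
\[
\pi^*\pi_*\chi_{ab}\cong\bL_a\otimes\bM_b\otimes N_0\otimes\bigotimes_{\phi\in\Phi'}\bN_\phi .
\]
Choose a complement $W_0$ of $\cH^1(\cO_{C_1})^{G_1}\oplus\cH^1(\cO_{C_2})^{G_2}$ in $\cH^1(\cO_Y)^G$. Writing $\cEnd_0$ for traceless endomorphisms, define
\begin{gather*}
U_{aa'}:=\cH^1(C_1,\cHom(\bL_{a'},\bL_a))^{G_1},\qquad
V_{bb'}:=\cH^1(C_2,\cHom(\bM_{b'},\bM_b))^{G_2},\\
W:=W_0\oplus\bigoplus_{\phi\in\Phi'}\cH^1(C_\phi,\cEnd_0\bN_\phi)^{G_\phi}.
\end{gather*}
Each of these forms acts as the identity on the remaining tensor factors.

\begin{proposition}\label{forms}
\begin{enumerate}
\item We have
\[
\cH^1(X,\cHom(\pi_*\chi_{a'b'},\pi_*\chi_{ab}))=\delta_{bb'}U_{aa'}\oplus\delta_{aa'}V_{bb'}\oplus\delta_{aa'}\delta_{bb'}W .
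\]
\item The wedge product is injective on $U_{aa'}\otimes V_{bb'}$, on $U_{aa'}\otimes(V_{bb}\oplus W)$, and on $V_{bb'}\otimes(U_{aa}\oplus W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We need the $G$-invariant part of $\cH^1(Y,\bigotimes_{\phi\in\Phi}B_\phi)$, where $B_\phi$ is $\cHom(\bL_{a'},\bL_a)$, $\cHom(\bM_{b'},\bM_b)$ or $\cEnd\bN_\phi$. Write $B_\phi=(D_\phi\otimes\cO)\oplus B'_\phi$. Here $D_\phi$ is the space of diagonal endomorphisms if the source and target of $B_\phi$ agree, and $D_\phi=0$ otherwise. The bundle $B'_\phi$ is a sum of line bundles, each general in a nonzero subtorus of $\Pic^0(C_\phi)$. When $D_\phi\neq0$, it is the regular representation of $G_\phi$, and its invariants are the scalars.

Expand the tensor product. The choices for distinct $\phi$ are independent, so by Lemma \ref{gv}(1) the terms with two or more factors $B'_\phi$ contribute nothing. By Lemma \ref{gv}(2) and Lemma \ref{group}(1), a term with one such factor contributes
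\[
\cH^1(C_\phi,B'_\phi)^{G_\phi}\otimes\bigotimes_{\psi\ne\phi}D_\psi^{G_\psi}.
\]
The term with no such factor occurs only if $(a,b)=(a',b')$. By Lemma \ref{group}(2) it contributes
\[
\cH^1(\cO_Y)^G\oplus\bigoplus_{\phi\in\Phi}(\overline{\Omega'_\phi}\otimes D_\phi)^{G_\phi}.
\]
The summand indexed by $\phi$ is the traceless part of $(\cH^1(\cO_{C_\phi})\otimes D_\phi)^{G_\phi}$. Adding up the contributions gives (1).

(2) By the conjugate of Lemma \ref{wedge} and by symmetry, it suffices to show that $V_{bb'}$ and $V_{bb}\oplus W$ restrict injectively to a general fibre of $\phi_1$. For $V_{bb'}$ this holds because the fibre dominates $C_2$.

An element of $V_{bb}\oplus W$ is the sum of a scalar form in $\cH^1(\cO_{C_2})^{G_2}\oplus W_0$ and of traceless forms acting on distinct tensor factors. If it vanishes on the fibre, so does each of these parts. The traceless parts come from pencils other than $\phi_1$, so they are zero. The scalar part lies in $\cH^1(\cO_{C_1})^{G_1}$, so it is zero by the choice of $W_0$.
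\end{proof}

\subsection{The integrability equations}

Let $\eta$, $\zeta$, $\omega$ run over bases of the spaces $U_{aa'}$, $V_{bb'}$, $W$ respectively, chosen so as to contain the $\alpha_x$ and the $\beta_x$. By Proposition \ref{forms}(1), an element of $\cH^1(\cEnd E_0)\otimes R$ has a unique expression
\begin{equation}\label{xi}
\xi=\sum\eta\otimes u_\eta+\sum\zeta\otimes v_\zeta+\sum\omega\otimes w_\omega .
\end{equation}
The coefficients are endomorphisms of $A_R$, subject only to the following conditions:
\begin{itemize}
\item for $\eta\in U_{aa'}$, we have $u_\eta=\eps_au_\eta\eps_{a'}$, and $u_\eta$ commutes with all $\eps'_b$;
\item for $\zeta\in V_{bb'}$, we have $v_\zeta=\eps'_bv_\zeta\eps'_{b'}$, and $v_\zeta$ commutes with all $\eps_a$;
\item $w_\omega$ commutes with all $\eps_a$ and all $\eps'_b$.
\end{itemize}

\begin{proposition}\label{cone}
Let $\xi$ reduce to $\theta$. Then $\xi\wedge\xi=0$ if and only if the $w_\omega$ are scalars and there is a product in $\Alg(R)$ for which the $u_\eta$ are left multiplications and the $v_\zeta$ are right multiplications. This product is unique.
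\end{proposition}

\begin{proof}
Forms from the same curve have zero product, and forms acting on different tensor factors anticommute. In particular any two elements of $W$ anticommute. Therefore
\begin{equation}\label{square}
\begin{split}
\xi\wedge\xi={}&\sum\eta\wedge\zeta\otimes[u_\eta,v_\zeta]+\sum\eta\wedge\omega\otimes[u_\eta,w_\omega]\\
&+\sum\zeta\wedge\omega\otimes[v_\zeta,w_\omega]+\tfrac12\sum\omega\wedge\omega'\otimes[w_\omega,w_{\omega'}].
\end{split}
\end{equation}
This proves that the condition is sufficient.

Conversely, assume $\xi\wedge\xi=0$. Call $u_\eta$ \emph{off-diagonal} if $\eta\in U_{aa'}$ with $a\ne a'$, and similarly for $v_\zeta$. Consider the component of \eqref{square} from the summand $(a',b')$ of $E_0$ to the summand $(a,b)$.
\begin{itemize}
\item If $a\ne a'$ and $b\ne b'$, it involves only $U_{aa'}\otimes V_{bb'}$.
\item If $a\neq a'$ and $b=b'$, it involves only $U_{aa'}\otimes(V_{bb}\oplus W)$.
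\item If $a=a'$ and $b\ne b'$, it involves only $V_{bb'}\otimes(U_{aa}\oplus W)$.
\end{itemize}
By Proposition \ref{forms}(2), the off-diagonal $u_\eta$ commute with all $v_\zeta$ and $w_\omega$, and the off-diagonal $v_\zeta$ commute with all $u_\eta$ and $w_\omega$.

Let $\mathfrak U$ be generated by the $\eps_a$ and the off-diagonal $u_\eta$. Let $\mathfrak V$ be generated by the $\eps'_b$ and the off-diagonal $v_\zeta$. These algebras commute. They reduce to $\lambda_A$ and $\rho_A$, since $\xi$ reduces to $\theta$. Lemma \ref{commutant} gives a unique product in $\Alg(R)$ for which they are the left and right multiplications.

Every $u_\eta$, off-diagonal or not, commutes with $\mathfrak V$ and so is a left multiplication. Likewise every $v_\zeta$ is a right multiplication. Each $w_\omega$ commutes with both algebras, so it is a scalar by Lemma \ref{alg}(2). Finally, for any product as in the statement, $\mathfrak U$ consists of left multiplications and satisfies $\mathfrak U\cdot1=A_R$. So the product is the one just found.
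\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_simple}]
By Proposition \ref{cone}, an $R$-point of $\cC$ over $\theta$ is the same as a product in $\Alg(R)$ together with elements
\[
u_\eta(1)\in A_{aa'}\otimes R,\qquad v_\zeta(1)\in A_{b'b}\otimes R,\qquad w_\omega\in R,
\]
which are arbitrary except for their reductions. So the formal neighbourhood of $\theta$ in $\cC$ is the product of $\Alg$ and a smooth functor. By Lemma \ref{model}(2) and Lemma \ref{alg}(1), $\Def_E$ has the singularity type of $Z_\Sigma$ at $(p,l)$. The bundle $E$ is simple by Proposition \ref{simple}, and its Chern classes vanish.
\end{proof}

\section{Proofs of Theorems \ref{thm_stable} and \ref{thm_bundles}}

We return to an arbitrary group $G$. The bundle $E$ is semistable but not stable, and we first determine the subsheaves responsible for this.

\begin{lemma}\label{subs}
For any polarization, a nonzero reflexive subsheaf $E_1\subset E$ of degree zero is an iterated extension of bundles $\pi_*\chi_{ab}$, and it contains some $S_j$.
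\end{lemma}

\begin{proof}
Since $E$ is slope semistable, $E_1$ agrees with its saturation in codimension one, so it is saturated. Filter $E$ by subbundles $E^{(k)}$ whose quotients are of the form $\pi_*\chi_{ab}$. Let $S\subset E_1$ be a saturated slope stable subsheaf of degree zero; it is locally free. Take $k$ minimal with $S\subset E^{(k)}$. Then $S\to E^{(k)}/E^{(k-1)}$ is a nonzero map of slope stable bundles of the same slope, hence an isomorphism. So $S$ is one of the $S_j$ by Proposition \ref{simple}. Moreover $E/S$ has a filtration of the same kind, and the first claim follows by repeating the argument for $E_1/S\subset E/S$.
\end{proof}

\subsection{Twisted endomorphisms and obstructions}

By Serre duality, $\Hom(E,E\otimes K_X)$ is dual to $\Ext^2(E,E)$. An \emph{obstruction class} of $E$ will mean an element of $\Ext^2(E,E)$ which actually arises from a deformation of $E$ and a small extension with one-dimensional kernel.

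\begin{proposition}\label{higgs}
There are a subspace $\cS\subset\Hom(E,E\otimes K_X)$, a point $o\in X$ and a linear form $\iota$ on the fibre $E_o$ such that:
\begin{enumerate}
\item $\iota$ is nonzero on the fibre of each $S_j$;
\item for every nonzero $\nu\in E_o$ there is $\sigma\in\cS$ with $\iota(\sigma(o)\nu)\ne0$;
\item $\cS$ is orthogonal to all obstruction classes of $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
By adjunction,
\[
\Hom(E,E\otimes K_X)=\bigoplus_{g\in G}\Hom(g^*E_Y,E_Y\otimes K_Y).
\]
For each $g$ we define a bundle $T_g$ with a map to $\cHom(g^*E_Y,E_Y)$, and we let $\cS$ be the sum of the images of the spaces $H^0(T_g\otimes K_Y)$.

For $g\notin G_*$ we take $T_g:=\cHom(g^*E_Y,E_Y)$. For $g\in G_*$, write $\alpha=\sum\alpha_x\,x$ and $\beta=\sum\beta_x\,x$, and define holomorphic bundles on $C_1$ and on $C_2$ by
\begin{align*}
\cA_g&:=\Big(\bigoplus L_a\otimes g^*L_{a'}^{-1}\otimes A_{aa'},\quad z\mapsto\bar\partial z+\alpha z-z\,g^*\alpha\Big),\\
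\cB_g&:=\Big(\bigoplus g^*M_{b'}^{-1}\otimes M_b\otimes A_{b'b},\quad z\mapsto\bar\partial z+z\beta-(g^*\beta)z\Big).
\end{align*}
Put $P_g:=N\otimes g^*N^{-1}$ and $T_g:=\cA_g\otimes\cB_g\otimes P_g$. The map $z\otimes z'\mapsto\lambda_z\rho_{z'}$ from $T_g$ to $\cHom(g^*E_Y,E_Y)$ is holomorphic.

\medskip
\noindent\textbf{Claim.} Each $T_g\otimes K_Y$ is generated by global sections at a general point.

\medskip
First, $H^0(K_Y\otimes P)\neq0$ for every $P\in\Pic^0(Y)$. Indeed, $K_Y\otimes K_{C_1}^{-1}\otimes K_{C_2}^{-1}$ is effective, so this holds for $P\in\Pic^0(C_1)+\Pic^0(C_2)$. Taking such a $P$ general, Lemma \ref{gv} gives $\chi(\cO_Y)>0$. The same lemma then gives a section for general $P\in\Pic^0(Y)$, and semicontinuity gives one for all $P$.

Next, an extension of generically generated bundles is generically generated as soon as the subbundle has $H^1=0$. For $g\notin G_*$ the claim therefore follows from \eqref{cross} and Serre duality.

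Let $g\in G_*$. The part of $\cA_g$ of positive degree in $A$ is a subbundle, filtered by line bundles which are general in $\Pic^0(C_1)$. The quotient is a direct sum of line bundles of degree zero. The same holds for $\cB_g$. Hence $\cA_g\otimes K_{C_1}$ and $\cB_g\otimes K_{C_2}$ are generically generated, which proves the claim if $P_g$ is trivial.

If $P_g$ is nontrivial, it has a factor which is general in a nonzero subtorus of $\Pic^0(C_\phi)$ for some $\phi\in\Phi'$. The positive degree part of $T_g$ is then filtered by line bundles to which Lemma \ref{gv}(1) applies, and the quotient is a direct sum of elements of $\Pic^0(Y)$. This proves the claim.

\medskip
Choose a general $y\in Y$, trivialize all the line bundles at $y$, and put $o=\pi(y)$. Then $E_o=\bigoplus_g(g^*E_Y)_y$, and each summand is identified with $A$. Let $\iota$ be the projection to the summand $g=1$, followed by a linear form $\iota_0$ on $A$ with $\iota_0(x_{sj})\ne0$ for all $j$. Then (1) holds.

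Let $\nu\in E_o$ have a nonzero component $\nu_g$. For $\sigma\in H^0(T_g\otimes K_Y)$ we have $\iota(\sigma(o)\nu)=\iota_0(\sigma(y)\nu_g)$. By the claim, the vectors $\sigma(y)\nu_g$ include the two-sided ideal generated by $\nu_g$. This ideal contains some $x_{sj}$ by Lemma \ref{alg}(3), which proves (2).

For (3), consider a deformation of $E$ over $R$ and a small extension $R'\to R$. By Lemma \ref{model}(2) the deformation comes from some $\xi$ as in Proposition \ref{cone}. Lift the structure constants in \eqref{products} to $R'$ arbitrarily. This gives a product on $A_{R'}$ which need not be associative. Lift also the elements $u_\eta(1)$, $v_\zeta(1)$ and the scalars $w_\omega$, and define $\xi'$ by \eqref{xi} using left and right multiplications.

The associator of the lifted product has values in $A\otimes\ker(R'\to R)$, so it depends only on the reductions of its arguments to $A$. Hence \eqref{square} gives
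\[
\xi'\wedge\xi'=\sum_{x,x'}\alpha_x\wedge\beta_{x'}\otimes[\lambda_x,\rho_{x'}],
\]
where $x,x'$ run over the arrows. This form is the direct image of an $\cEnd E_Y$-valued form, and it raises the degree in $A$ by two. If $\sigma\in\cS$ belongs to the summand of some $g\ne1$, the composite with $\sigma$ moves every sheet of $\pi$, so its trace is zero. If $\sigma$ belongs to the summand $g=1$, it does not lower the degree in $A$, so the trace is again zero. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm_stable}}

Let $Q:=\cO_o$ and define $F$ by the exact sequence
\[
0\to F\to E\xrightarrow{\ \iota\ }Q\to0 .
\]
Then $c_1(F)=0$ and $c_2(F)=1$.

We check that $F$ is Gieseker stable. It is slope semistable, so it suffices to consider a saturated subsheaf $F_1$ of degree zero with $0<\rk F_1<\rk F$. Its saturation $E_1$ in $E$ satisfies $F_1=E_1\cap F$. By Lemma \ref{subs}, $E_1$ has vanishing Chern classes and contains some $S_j$. So $F_1$ has colength one in $E_1$, by Proposition \ref{higgs}(1). Therefore
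\[
\frac{\chi(F_1(nH))}{\rk F_1}=\chi(\cO_X(nH))-\frac1{\rk F_1}<\chi(\cO_X(nH))-\frac1{\rk F}=\frac{\chi(F(nH))}{\rk F}.
\]

Let $D$ be the deformation functor of the triple $(E,Q,\iota)$. The map $D\to\Def_E$ is smooth, since a length one quotient of a vector bundle is a point of the associated projective bundle. It remains to show that the map $D\to\Def_F$ given by the kernel is smooth.

A tangent space and an obstruction space for $D$ are $H^1(\mathbb T)$ and $H^2(\mathbb T)$, where
\[
\mathbb T:=\operatorname{Cone}\big(\RHom(E,E)\oplus\RHom(Q,Q)\to\RHom(E,Q)\big)[-1]
\]
(compare \cite[Section 2.4]{FM}). Identify $F$ with the complex $[E\to Q]$. Then $\mathbb T$ is the part of $\RHom(F,F)$ which preserves the subcomplex $Q[-1]$, and the quotient is $\RHom(Q,E)[1]$. The group $\Ext^k(Q,E)$ vanishes for $k\ne2$, and $\Ext^2(Q,E)\cong E_o$. We get an exact sequence
\[
0\to H^1(\mathbb T)\to\Ext^1(F,F)\to E_o\xrightarrow{\ \delta\ }H^2(\mathbb T)\to\Ext^2(F,F).
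\]
The image of $\delta(\nu)$ in $\Ext^2(E,E)$ is the Yoneda product $\pm\,\nu\circ\iota$. Its Serre pairing with $\sigma\in\Hom(E,E\otimes K_X)$ is $\iota(\sigma(o)\nu)$, up to a nonzero constant. By Proposition \ref{higgs}(2),
\begin{equation}\label{detect}
\text{the image of $\delta(\nu)$ in $\Ext^2(E,E)$ is orthogonal to $\cS$ only if $\nu=0$.}
\end{equation}

In particular $\delta$ is injective, so $D\to\Def_F$ is bijective on tangent spaces. Now consider a triple over $R$ whose kernel lifts along a small extension with one-dimensional kernel. Its obstruction maps to zero in $\Ext^2(F,F)$, so it equals $\delta(\nu)$ for some $\nu$. Its image in $\Ext^2(E,E)$ is an obstruction class of $E$. By Proposition \ref{higgs}(3) and \eqref{detect} we get $\nu=0$, so the triple lifts.

Thus $D\to\Def_F$ is smooth, and $M_H(\rk F;0,1)$ has at $[F]$ the singularity type of $\Def_E$. \qed

\subsection{Proof of Theorem \ref{thm_bundles}}

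Here $Y=X=C_1\times C_2$, and $E$ is an iterated extension of the line bundles $\chi_{ab}$. Let $\Lambda=\Lambda_1\boxtimes\Lambda_2$ be a general line bundle of bidegree $(m-1,-1)$, so that $\deg_H\Lambda=-1$.

Since $m-1\ge g_1$, a general line bundle of degree $m-1$ on $C_1$ has $H^0\neq0$ and $H^1=0$. Since $g_2\ge2$, a general line bundle of degree one on $C_2$ has $H^0=0$. The K\"unneth formula gives
\[
\Ext^1(\Lambda,\chi_{ab})=0,\qquad \Ext^2(\chi_{ab},\Lambda)=0,\qquad\Ext^1(\chi_{ab},\Lambda)\ne0 .
\]
Hence $\Ext^1(\Lambda,E)=\Ext^2(E,\Lambda)=0$, and each map $\Ext^1(E,\Lambda)\to\Ext^1(S_j,\Lambda)$ is a surjection onto a nonzero space. So there is an extension
\[
0\to\Lambda\to E'\to E\to0
\]
which does not split over any $S_j$.

The deformation functor of this exact sequence is smooth over $\Def_E\times\Def_\Lambda$, because $\Ext^2(E,\Lambda)=0$. It is smooth over $\Def_{E'}$, because the obstruction space $\Ext^1(\Lambda,E)$ of the relative Quot scheme vanishes. As $\Def_\Lambda$ is smooth, $\Def_{E'}$ has the singularity type of $\Def_E$.

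Suppose that $S\subset E'$ is a nonzero saturated subsheaf of smaller rank with $\mu_H(S)\ge\mu_H(E')$. Then $\deg_HS>-1$, so $\deg_HS\ge0$. Subsheaves of $E$ have degree at most zero, and nonzero subsheaves of $\Lambda$ have negative degree. Hence $S\cap\Lambda=0$, and $S$ maps isomorphically onto a reflexive subsheaf of $E$ of degree zero. By Lemma \ref{subs} the extension splits over some $S_j$, a contradiction. So $E'$ is $\mu_H$-stable. \qed

\section{Examples and counterexamples}\label{sec_ex}

We first list surfaces to which the theorems apply and give a group theoretic consequence of Lemma \ref{commutant}. We then discuss the assumptions.

\subsection{Surfaces satisfying the assumption}

\begin{example}
Condition $(\ast)$ holds in the following cases.
\begin{enumerate}
\item Surfaces mapping onto a product of two curves of genus at least two, such as Atiyah's Kodaira fibrations \cite{At}. Every surface is dominated by one of these.
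\item Quotients of such a product by a finite group acting freely. These include surfaces with $p_g=q=0$, and among them Beauville's rigid surface \cite{BCG}.
\item Hirzebruch's ball quotient obtained as a $(\mathbb Z/5)^5$-cover of the quintic del Pezzo surface \cite{Hi}. The five conic bundles induce pencils over the Fermat quintic curve.
\end{enumerate}
\end{example}

If $X$ is defined over a number field, so are its moduli spaces. In that case Theorem \ref{thm_stable} is a classification: the singularity types of moduli of stable sheaves on $X$ are exactly those of schemes of finite type over $\QQ$.

\begin{remark}
By Catanese's isotropic subspace theorem \cite{Ca}, every plane in $H^1(Y,\CC)$ on which the cup product vanishes comes from a pencil. Hence $Y$ has two distinct pencils if and only if there are two such planes whose product in $H^2(Y,\CC)$ has dimension at least two. The kernel of $\bigwedge^2H^1(Y,\CC)\to H^2(Y,\CC)$ depends only on $\pi_1(Y)$. So $(\ast)$ is a property of $\pi_1(X)$.
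\end{remark}

\subsection{Representations of a product of free groups}

In \cite{KM} the target group is fixed and the Artin group varies with the singularity. If the dimension is allowed to grow instead, a single right-angled Artin group suffices. Let $\mathbf F_2$ be the free group on two generators.

\begin{corollary}
The schemes $\Hom(\mathbf F_2\times\mathbf F_2,GL_r)$, $r\ge1$, satisfy Murphy's law.
\end{corollary}

\begin{proof}
Let $z_1=\sum r_ae_a$ with distinct nonzero $r_a\in\CC$, and let $z_2$ be the sum of $1$ and all the arrows. These units generate $A$. Let the generators of the first factor act on $A$ by $\lambda_{z_1},\lambda_{z_2}$, and those of the second by $\rho_{z_1},\rho_{z_2}$.

In a deformation over $R$, the spectral projectors of the lifts of $\lambda_{z_1}$ and $\rho_{z_1}$ commute. So they become the $\eps_a$ and the $\eps'_b$ after conjugation by a matrix reducing to the identity, and such matrices form a torsor under a smooth group. After this normalization Lemma \ref{commutant} applies. It identifies the deformation with a product in $\Alg(R)$, two lifts of $z_1$ in $\bigoplus Re_a$, and two lifts of $z_2$ in $A_R$. We conclude by Lemma \ref{alg}(1).
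\end{proof}

\subsection{Can the assumptions be weakened?}

\begin{remark}\label{sharp}
The value $c_2=1$ in Theorem \ref{thm_stable} cannot be lowered, on any surface. For $c_2<0$ the space $M_H(r;0,c_2)$ is empty by Bogomolov's inequality. A semistable sheaf with $c_1=c_2=0$ is an iterated extension of slope stable bundles with vanishing Chern classes \cite[Theorem 2]{Si}. So the points of $M_H(r;0,0)$ are slope stable bundles, and these are flat \cite{Do}. By \cite{Na} and \cite{GM} the singularities of $M_H(r;0,0)$ are then quadratic cones. For instance, the type of $\CC[x]/(x^3)$ does not occur.
\end{remark}

\begin{remark}
Condition $(\ast)$ cannot simply be dropped, since all the spaces $\Spl(r;c_1,c_2)$ are smooth on a K3 or abelian surface \cite{Mu}. A product of two elliptic curves shows that the genus condition cannot be relaxed to genus one for both curves. A surface satisfying $(\ast)$ is of general type and has infinite fundamental group. Whether Murphy's law holds for stable sheaves on every surface of general type is left open.
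\end{remark}

\end{document}
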